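\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\reg}{\operatorname{reg}}
\newcommand{\sing}{\operatorname{sing}}
\newcommand{\dive}{\operatorname{div}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[A De Giorgi theorem for even solutions]{A De Giorgi type theorem for even solutions of bistable diffusion equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study bounded solutions of $-\Delta u=u-u^3$ in $\R^n$ which are even in each coordinate, increasing in $|x_i|$ for $p$ of the coordinates, and decreasing in $|x_i|$ for the other $q$, where $p,q\geq2$. The saddle-shaped solution of Cabr\'e and Terra is the basic example.

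We prove that, if $n\leq 8$, every such solution is invariant under $O(p)\times O(q)$ and is asymptotic to a Simons--Lawson cone. We make no assumption on its stability, its energy, or its behavior at infinity. We also show that the result is false for $n=9$. In every dimension, under a limiting condition along four coordinate axes, we prove that the solution is asymptotic to the product of a Simons--Lawson cone and a Euclidean space. The main ingredient is a classification, valid in all dimensions, of the minimal cones having the same monotonicity.
\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the symmetry of bounded solutions of the Allen--Cahn equation
\begin{equation}\label{AC}
-\Delta u=u-u^3\quad\text{in }\R^n.
\end{equation}
De Giorgi conjectured that a solution which is monotone in one direction depends on only one variable, at least if $n\leq8$. This was proved for $n=2$ in \cite{GG}, for $n=3$ in \cite{AC}, for $n\le 8$ under a limiting condition by Savin \cite{Sa}, and recently in full in \cite{O}. It is false for $n\geq9$ \cite{DKW}.

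Jerison and Monneau \cite{JM} related the conjecture to solutions which are \emph{even in each coordinate}. This led Cabr\'e and Terra \cite{CT1} to look for even solutions among functions of two radial variables. For $n=p+q$ and $x=(x^1,x^2)\in\R^p\times\R^q$, let
$$s=|x^1|,\qquad t=|x^2|,\qquad \C_{p,q}=\{(q-1)s^2=(p-1)t^2\}.$$
For $p,q\geq2$, $\C_{p,q}$ is a Lawson cone and has zero mean curvature. When $p=q$ it is the Simons cone. The saddle-shaped solution of \cite{CT1} depends only on $s$ and $t$, is odd with respect to the Simons cone, and is positive in $\{s>t\}$. It is unique, increasing in $s$, and decreasing in $t$ \cite{CT2,Ca}. It is unstable for $n=4,6$ \cite{CT1,CT2}, while Lee and Sarnataro \cite{LS} have shown that it is a global minimizer for $n\geq8$. Other solutions depending on $s$ and $t$ were found by Pacard and Wei \cite{PW} and by Liu, Wang, and Wei \cite{LWW}.

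In all these works, either the double radial symmetry or the cone at infinity is given in advance. We ask here whether both are forced by the equation. An even function cannot be monotone in a direction, and the natural substitute for the hypothesis of De Giorgi is the following. We write $u_i=\partial_{x_i}u$.

\begin{definition}
Let $n=p+q$. A bounded solution $u$ is \emph{$(p,q)$-monotone} if it is even in each coordinate and
$$u_i>0\ \text{ in }\{x_i>0\}\ \text{ for } i\leq p,\qquad u_j<0\ \text{ in }\{x_j>0\}\ \text{ for } j>p.$$
\end{definition}

This definition involves only a finite group of symmetries, and it imposes no relation between different coordinates. Our main result is the following.

\begin{theorem}\label{main}
Let $p,q\geq2$ and $n=p+q\leq8$. Then every $(p,q)$-monotone solution of \eqref{AC} depends only on $s$ and $t$, and is asymptotic to $\C_{p,q}$.
\end{theorem}

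Here ``asymptotic'' means that the blow-downs of $u$ converge to the cone with multiplicity one; see section 2. The critical dimension is the same as in the conjecture of De Giorgi.

\begin{theorem}\label{counter}
There exists a $(5,4)$-monotone solution of \eqref{AC} in $\R^9$ which is not invariant under $O(5)\times O(4)$. It is asymptotic to a cylinder $\C_{4,4}\times\R$.
\end{theorem}

Such cylinders are the only obstruction to symmetry. We prove this in all dimensions, and for general bistable equations
\begin{equation}\label{eq}
-\Delta u=f(u)\quad\text{in }\R^n,\qquad f=-G'.
\end{equation}
We assume that $G$ is smooth and has exactly three critical points $-1<\vartheta<1$, with
\begin{equation}\label{HG}
G(\pm1)=0,\qquad G''(\pm1)>0,\qquad G''(\vartheta)<0.
\end{equation}

\begin{theorem}\label{general}
Let $p,q\geq2$, and let $u$ be a $(p,q)$-monotone solution of \eqref{eq} such that
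\begin{equation}\label{lim}
\lim_{\tau\to\infty}u(\tau e_i)=1\ \text{ for } i=1,2,\qquad
\lim_{\tau\to\infty}u(\tau e_j)=-1\ \text{ for } j=n-1,n.
\end{equation}
\begin{enumerate}
\item[(a)] There are sets $I\subset\{1,\dots,p\}$ and $I'\subset\{p+1,\dots,n\}$, with $p'\geq2$ and $q'\geq2$ elements, such that $u$ is asymptotic to
$$\Big\{(q'-1)\sum_{i\in I}x_i^2=(p'-1)\sum_{j\in I'}x_j^2\Big\}\cong\C_{p',q'}\times\R^{k}.$$
Moreover, either $k=0$ or $p'+q'\geq8$.
\item[(b)] If $k=0$, and in particular if $n\leq8$, then $u$ depends only on $s$ and~$t$.
\end{enumerate}
\end{theorem}

Behind this theorem lies a rigidity property of minimal cones which requires no stability. We denote by $\sigma_i$ the reflection across $\{x_i=0\}$.

\begin{theorem}\label{cones}
Let $n\geq4$, and let $\C\subset\R^n$ be the support of a nonzero stationary integral $(n-1)$-varifold which is a cone. Assume that $\mathcal H^{n-3}(\sing\C)=0$ and that $\sigma_i\C=\C$ for all $i$. Assume also that $\reg\C$ has a continuous unit normal $\nu$ such that, for each $i$,
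$$\nu(\sigma_ix)=\sigma_i\nu(x)\quad\text{and}\quad x_i\nu_i\ \text{ does not change sign.}$$
Then, up to a permutation of the coordinates, $\C=\C_{p,q}\times\R^k$ for some $p,q\geq2$ and $k\geq0$.
\end{theorem}

Theorem \ref{main} removes the radial symmetry from the characterization of the saddle solution. It also extends the instability theorem of \cite{CT1} to the whole monotone class.

\begin{corollary}\label{coro}
Let $u$ be a $(p,q)$-monotone solution of \eqref{AC}, with $p,q\geq2$. If $n\leq7$, then $u$ has infinite Morse index. If $p=q\leq4$ and $u(x^2,x^1)=-u(x^1,x^2)$, then $u$ is the saddle-shaped solution.
\end{corollary}

Let us comment on the proofs and on earlier work. On the link $M$ of a minimal cone, the functions $x_i$ and $\nu_i$ solve linear equations whose potentials differ by $|A|^2-\dim M$. Perdomo \cite{P} used this to study the Morse index. C.~Wang and P.~Wang \cite{WW}, extending an argument of Ros, deduced that $|A|^2-\dim M$ has nonnegative mean when $M$ is embedded, is not an equator, and has all the symmetries $\sigma_i$. Our observation is that the sign condition on $x_i\nu_i$ allows one to exchange the roles of $x_i$ and $\nu_i$, which gives the opposite inequality.

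For minimal hypersurfaces, the passage from the symmetry of the cone to that of the hypersurface is due to Simon and Solomon \cite{SS} and to Mazet \cite{Ma}. For minimizers of \eqref{AC} with a prescribed expansion along the Simons cone, see \cite{LS}. Our solutions may have infinite Morse index, and no rate of convergence to the cone is known beforehand. We use instead a Hardy inequality for functions which are odd in two variables. It is a lower semicontinuity property of the second variation, in the spirit of \cite{CM}. The counter-example comes from a fixed point argument with two parameters, and from a normalization inspired by \cite{JM}.

We do not treat the case $\min\{p,q\}=1$, which contains solutions with two nearly parallel layers such as those of \cite{GLW}. Nor do we classify the stable solutions in $\R^8$ without monotonicity. Halavati, Lihn, and Spolaor have announced that the nonflat \emph{area-minimizing} cones in $\R^8$ are quadratic, as reported in \cite{X}. We do not use that result, and it does not apply to the cones considered here, which need not be stable.

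Section 2 recalls the known results that we use. Theorem \ref{cones} is proved in section 3, and part (a) of Theorem \ref{general} in section 4. Section 5 contains the proofs of part (b), of Theorem \ref{main}, and of Corollary \ref{coro}. Section 6 is devoted to Theorem \ref{counter}.

\section{Blow-down limits, stable solutions, and the saddle solution}

Every nonconstant bounded solution of \eqref{eq} satisfies $|u|<1$ and the bound of Modica \cite{M1},
\begin{equation}\label{modica}
|\nabla u|^2\leq2G(u).
\end{equation}
The energy and its second variation are
$$\mathcal E(u,\Omega)=\int_\Omega\Big\{\frac12|\nabla u|^2+G(u)\Big\},\qquad
Q_u(\xi)=\int_{\R^n}\big\{|\nabla\xi|^2+G''(u)\xi^2\big\}.$$
The solution is \emph{stable} in an open set if $Q_u(\xi)\geq0$ for all $\xi$ with compact support in it. If $\sum_j\chi_j^2=1$, we have the localization formula
\begin{equation}\label{IMS}
Q_u(\xi)=\sum_jQ_u(\chi_j\xi)-\int\xi^2\sum_j|\nabla\chi_j|^2.
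\end{equation}

Let $u^\varepsilon(x)=u(x/\varepsilon)$, $\mu^\varepsilon=\{\frac\varepsilon2|\nabla u^\varepsilon|^2+\frac1\varepsilon G(u^\varepsilon)\}\,dx$, and $c_0=\int_{-1}^1\sqrt{2G}$. We say that $u$ is \emph{asymptotic} to a cone $\C$ if $\mu^\varepsilon\rightharpoonup c_0\,\mathcal H^{n-1}|_{\C}$ as $\varepsilon\to0$. Recall that $R^{1-n}\mathcal E(u,B_R(x))$ is nondecreasing in $R$ \cite{M2}. Together with this fact, the theorems of Hutchinson--Tonegawa and Tonegawa--Wickramasekera give the following.

\begin{theorem}[\cite{HT,TW}]\label{blow}
Let $u$ be a nonconstant bounded solution of \eqref{eq} with $\mathcal E(u,B_R)\leq CR^{n-1}$. Every sequence $\varepsilon\to0$ has a subsequence along which $\mu^\varepsilon\rightharpoonup c_0\|V\|$, where $V$ is a nonzero stationary integral varifold and a cone. Let $\C$ be its support, and let $U$ be an open cone.
\begin{enumerate}
\item[(a)] $u^\varepsilon$ converges locally uniformly in $\R^n\setminus\C$ to a function with values $\pm1$. This function changes sign across the regular points of multiplicity one.
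\item[(b)] If $u$ is stable in $U$ outside of a compact set, then $U\cap\reg\C$ is stable, and $U\cap\sing\C$ has dimension at most $n-8$ (it is empty if $n\leq7$).
\item[(c)] If $u$ minimizes the energy in every ball compactly contained in $U$, then $V$ has multiplicity one in $U$.
\end{enumerate}
\end{theorem}

K.~Wang \cite{W} proved two results under the hypothesis that the energy ratio is close enough to that of one planar layer. If this holds in a ball, the level sets $\{u^\varepsilon=\lambda\}$ with $|\lambda|\le 1-b$ are uniformly $C^{1,\alpha}$ graphs in a smaller ball. If it holds at infinity, the solution is one-dimensional. We use them in the following form.

\begin{theorem}[\cite{W}]\label{allard}
Let $u$ be asymptotic to a cone $\C$ which is smooth away from $0$, and let $b\in(0,1)$. On compact subsets of $\R^n\setminus\{0\}$, the level sets $\{u^\varepsilon=\lambda\}$ are normal graphs over $\C$ which tend to $\C$ in $C^1$, uniformly for $|\lambda|\leq1-b$. Moreover, $|\nabla u|^2/2G(u)\to1$ as $|x|\to\infty$ within $\{|u|\leq1-b\}$.
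\end{theorem}

For the last statement, take a limit of translates of $u$ along points of that set going to infinity. By the monotonicity formula, its energy ratio is at most that of a planar layer. It is therefore a planar layer, and equality holds for it in \eqref{modica}.

The next two results concern equation \eqref{AC}. We use the first one only to verify \eqref{lim}.

\begin{theorem}[\cite{O}; see also \cite{L}]\label{stableDG}
If $n\leq7$, every bounded stable solution of \eqref{AC} is $\pm1$ or has the form $u_0(e\cdot x+c)$, where $|e|=1$ and $u_0(\tau)=\tanh(\tau/\sqrt2)$.
\end{theorem}

\begin{theorem}\label{saddle}
Let $w=w(s,t)$ be the saddle-shaped solution of \eqref{AC} in $\R^8$.
\begin{enumerate}
\item[(a)] $w$ is $(4,4)$-monotone, and $w-u_0((s-t)/\sqrt2)\to0$ at infinity \cite{CT2,Ca}.
\item[(b)] $w$ is a global minimizer \cite{LS}.
\item[(c)] There are solutions $w_\lambda$ in $\R^8$, depending continuously on $\lambda\geq\lambda_0$, such that $w<w_\lambda<1$ and $w_\lambda\to1$ locally uniformly as $\lambda\to\infty$.
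\end{enumerate}
\end{theorem}

The family in (c) is that of \cite{PW}. Its continuity, ordering, and limit are given in \cite[Section 2]{LWW}. A minimizer lying below the family is constructed there, and \cite{LS} identifies this minimizer with $w$. Theorem \ref{saddle} is needed only in section 6.

\section{Classification of even monotone minimal cones}

\begin{proof}[Proof of Theorem \ref{cones}]
Since $\C$ is connected and $\mathcal H^{n-3}(\sing\C)=0$, a theorem of Ilmanen \cite[Theorem A]{I} gives that $\reg\C$ is connected. In particular, the multiplicity is constant.

If $\nu_i\equiv0$ for some $i$, stationarity gives $\int_\C\partial_i\psi=\int_\C\dive_\C(\psi e_i)=0$ for all $\psi\in C^1_c(\R^n)$. Hence $\C$ is invariant under translations along $e_i$. We remove all such variables. We are left with a cone in $\R^m$, still called $\C$, for which no $\nu_i$ vanishes identically. Its singular set is empty if $m\leq3$, and is $\mathcal H^{m-3}$-null otherwise. Now, $\C$ is not a hyperplane. Indeed, by symmetry it would be some $\{x_i=0\}$, and there $\nu(\sigma_ix)=\sigma_i\nu(x)$ fails. Thus the origin is singular and $m\geq4$.

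Let $M=\reg\C\cap S^{m-1}$. This is a connected minimal hypersurface of the sphere, and on it
$$\Delta x_i=-(m-2)x_i,\qquad\Delta\nu_i=-|A|^2\nu_i.$$
On $M\cap\{x_i=0\}$ we have $\nu_i=0$ by symmetry, and hence $|\nabla x_i|=1$. Therefore
$$\kappa_i:=\nu_i/x_i$$
is smooth in $M$. It has no zeros. Otherwise, by the strong maximum principle or by the Hopf lemma, $\nu_i$ would vanish in an open set, and then in all of $M$ by analyticity. We have
$$\dive(x_i^2\nabla\kappa_i)=x_i\Delta\nu_i-\nu_i\Delta x_i=-\big(|A|^2-(m-2)\big)x_i^2\kappa_i .$$

Consider the vector field and the function
$$Z=\sum_i x_i^2\Big(\kappa_i-\frac1{\kappa_i}\Big)\nabla\kappa_i,\qquad
F=\sum_ix_i^2\Big(1+\frac1{\kappa_i^2}\Big)|\nabla\kappa_i|^2.$$
Since $\sum_i x_i^2\kappa_i^2=|\nu|^2=1=\sum_ix_i^2$, the curvature terms cancel:
\begin{equation}\label{key}
\dive Z=F-\big(|A|^2-(m-2)\big)\sum_ix_i^2(\kappa_i^2-1)=F .
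\end{equation}
In addition, by the Cauchy--Schwarz inequality,
$$|Z|^2\leq F\sum_ix_i^2\,\frac{(\kappa_i^2-1)^2}{\kappa_i^2+1}\leq F\sum_ix_i^2(\kappa_i^2+1)=2F.$$
Multiplying \eqref{key} by $\zeta^2$, with $\zeta$ Lipschitz and compactly supported in $M$, we obtain
$$\int_MF\zeta^2\leq8\int_M|\nabla\zeta|^2 .$$
The link has dimension $m-2$, its area in balls of radius $r$ is at most $Cr^{m-2}$, and its singular set is compact and $\mathcal H^{m-4}$-null. Thus the usual covering argument gives cut-off functions $\zeta\to1$ with $\int_M|\nabla\zeta|^2\to0$. We conclude that $F\equiv0$, and every $\kappa_i$ is constant.

Hence $\nu=Dx$ on $M$, where $D=\operatorname{diag}(\kappa_i)$. Differentiating, we see that $D$ maps $T_xM$ into itself and has trace zero there. Being symmetric, $D$ also preserves the span of $x$ and $\nu$. Since $D\nu\cdot x=|\nu|^2=1$, we have $D\nu=x+\alpha\nu$ for some $\alpha$. At a point where no coordinate vanishes, this reads $\kappa_i^2=1+\alpha\kappa_i$. Thus each $\kappa_i$ equals $c$ or $-1/c$, where $c>0$ and $\alpha=c-1/c$. Both values occur, since $x\cdot Dx=0$. If $p$ and $q$ are their multiplicities, then
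$$0=\operatorname{tr}D-\alpha=(p-1)c-(q-1)/c .$$
As $p+q=m\geq4$, we get $p,q\geq2$ and $c^2=(q-1)/(p-1)$. Now $x\cdot Dx=0$ says that $\C\subset\C_{p,q}$, and equality follows from the constancy theorem.
\end{proof}

Note that the two groups of variables of $\C_{p,q}$ are those for which $\kappa_i>0$ and $\kappa_i<0$, respectively.

\section{The asymptotic cone of a monotone solution}

In this section and the next one, $u$ is a $(p,q)$-monotone solution of \eqref{eq}. Each $u_i$ solves the linearized equation and, by the Hopf lemma, $u_i/x_i$ is smooth and never zero. Hence, for every $\xi\in C_c^\infty(\R^n)$ vanishing on $\{x_i=0\}$,
\begin{equation}\label{ground}
Q_u(\xi)=\int u_i^2\,|\nabla(\xi/u_i)|^2\geq0.
\end{equation}
In particular, $u$ is stable in every open coordinate half-space. As a consequence, every limit of translates $u(x_k+\cdot)$ with $|x_k|\to\infty$ is stable in $\R^n$.

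\begin{lemma}\label{energy}
We have $\mathcal E(u,B_R)\leq CR^{n-1}$ for all $R\geq1$.
\end{lemma}

\begin{proof}
The total variation of $u$ on each line parallel to a coordinate axis is at most $4$. Thus $\int_{B_R}|\nabla u|\leq CR^{n-1}$. Since $\nabla u$ is bounded, this controls the Dirichlet energy. Multiplying the equation by $f(u)$ and by a cut-off function, we also get
$$\int_{B_R}f(u)^2\leq C\int_{B_{R+1}}|\nabla u|\leq CR^{n-1}.$$
For $b$ small we have $G(u)\leq Cf(u)^2$ outside of $T=\{|u|\leq1-b\}$. It remains to bound $|T\cap B_R|$.

There are $r_0,c>0$ such that $\int_{B_{r_0}(x)}|\nabla u|\geq c$ for all $x\in T$ with $|x|\geq r_0$. Otherwise some limit of translates at infinity would be a constant in $[-1+b,1-b]$. This constant could only be $\vartheta$, which is unstable by \eqref{HG}. Integrating in $x\in T\cap B_R$, we obtain $|T\cap B_R|\leq CR^{n-1}$.
\end{proof}

The next lemma is a variant of the minimality result of \cite{AAC}.

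\begin{lemma}\label{minim}
Assume \eqref{lim}, and let $i\in\{1,2\}$ and $j\in\{n-1,n\}$. Then $u$ minimizes the energy in every ball $B$ compactly contained in $\{x_i>0,\ x_j>0\}$.
\end{lemma}

\begin{proof}
Let $v$ be a minimizer in $B$ with $v=u$ on $\partial B$. Then $|v|<1$ in $\overline B$. By \eqref{lim} and the strong maximum principle, $u(\cdot+\tau e_i)\to1$ uniformly in $B$ as $\tau\to\infty$. Moreover, $u(\cdot+\tau e_i)>v$ on $\partial B$ for all $\tau>0$. Decreasing $\tau$ from $+\infty$ to $0$ and using the strong maximum principle, we get $v\leq u$. The translates $u(\cdot+\tau e_j)$ give $v\geq u$ in the same way.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}(a)]
By Lemma \ref{energy} we can apply Theorem \ref{blow}. Let $V$ be a blow-down limit, with support $\C$. The open coordinate half-spaces cover $\R^n\setminus\{0\}$, and hence $\sing\C\setminus\{0\}$ has dimension at most $n-8$. Since $n\geq4$, we get $\mathcal H^{n-3}(\sing\C)=0$. As in section 3, $\reg\C$ is connected and the multiplicity is constant.

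The hypersurface $\reg\C$ is contained in at most one coordinate hyperplane. Thus, by analyticity, we can choose $i\in\{1,2\}$ and $j\in\{n-1,n\}$ such that $x_ix_j\not\equiv0$ on it. By symmetry, it then meets $\{x_i>0,\ x_j>0\}$. Lemma \ref{minim} and Theorem \ref{blow}(c) show that the multiplicity is one.

By Theorem \ref{blow}(a), $\reg\C$ has a unit normal $\nu$ pointing into $\{\lim u^\varepsilon=1\}$. The function $\lim u^\varepsilon$ inherits the evenness and the monotonicity of $u$. Hence $\nu(\sigma_ix)=\sigma_i\nu(x)$, and $x_i\nu_i$ is nonnegative for $i\leq p$ and nonpositive for $i>p$. By Theorem \ref{cones} and the remark after its proof, $\C$ is one of the cones in the statement. If $k\geq1$, its singular set has dimension $k$, and thus $k\leq n-8$.

Finally, the set of limit points of the continuous curve $\varepsilon\mapsto\mu^\varepsilon$ is connected, and we have shown that it is finite. Therefore the limit is unique.
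\end{proof}

\section{Double radial symmetry in dimensions $n\leq8$}

We now assume that $u$ is asymptotic to $\C=\C_{p,q}$. Let $X$ be the space of functions in $C^\infty_c(\R^n)$ which are odd in $x_1$ and odd in $x_2$. By \eqref{ground}, $Q_u\geq0$ on $X$.

On $\C$ we have $|A|^2=(n-2)/|x|^2$. The first factor of the link of $\C$ is a sphere $S^{p-1}$ of radius $\sqrt{(p-1)/(n-2)}$. On functions odd in $x_1$ and $x_2$, the first eigenvalue of this sphere is $2p(n-2)/(p-1)$. Using also Hardy's inequality in the radial variable, we find that
\begin{equation}\label{hardycone}
Q_\C(\eta):=\int_\C\big\{|\nabla\eta|^2-|A|^2\eta^2\big\}\geq\Lambda\int_\C\frac{\eta^2}{|x|^2}
\end{equation}
for every $\eta\in H^1$ with compact support in $\C\setminus\{0\}$ which is odd in $x_1$ and $x_2$. Here
\begin{equation}\label{Lambda}
\Lambda=\frac{(n-3)^2}{4}+(n-2)\,\frac{p+1}{p-1}>\frac{(n-1)^2}{4}.
\end{equation}
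The next lemma transfers this inequality to $u$.

\begin{lemma}\label{hardy}
For each $\Lambda'\in(0,\Lambda)$ there exists $R_0$ such that
$$Q_u(\xi)\geq\Lambda'\int\frac{\xi^2}{|x|^2}\qquad\text{for all $\xi\in X$ supported in }\{|x|>R_0\}.$$
\end{lemma}

\begin{proof}
Given $\delta>0$, there is a radial partition $\sum_k\theta_k^2=1$ of $\R^n\setminus\{0\}$ with $\sum_k|\nabla\theta_k|^2\leq\delta|x|^{-2}$, in which each $\theta_k$ is supported in an annulus
$$\mathcal A_R=\{R<|x|<LR\},\qquad L=L(\delta).$$
By \eqref{IMS}, it suffices to prove the lemma for $\xi$ supported in $\mathcal A_R$, with $L$ fixed and $R$ large. Fix $\Lambda''\in(\Lambda',\Lambda)$. Let $T=\{|u|\leq1-b\}$, where $b$ is small and will be chosen below.

Take smooth functions $\chi_0,\dots,\chi_p$ in $\R^n\setminus\{0\}$, homogeneous of degree zero and with $\sum_j\chi_j^2=1$, having the following properties. Near $\C$, the function $\chi_0$ vanishes and the others depend only on $x^1/|x^1|$. For $j\geq1$, $\chi_j$ vanishes near $\{x_j=0\}$. Let $P=\sum_j|\nabla\chi_j|^2\leq C|x|^{-2}$, and write $\nu=\nabla u/|\nabla u|$.

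\smallskip
\emph{Step 1.} We claim that if $R$ is large, $|\lambda|\leq1-b$, and $\Gamma=\{u=\lambda\}$, then
\begin{equation}\label{level}
\sum_{j=1}^p\int_\Gamma|\nabla u|\,\nu_j^2\,\Big|\nabla_\Gamma\frac{\chi_j\eta}{\nu_j}\Big|^2\geq\int_\Gamma|\nabla u|\Big(P+\frac{\Lambda''}{|x|^2}\Big)\eta^2
\end{equation}
for every $\eta\in C^\infty_c(\Gamma\cap\mathcal A_R)$ which is odd in $x_1$ and $x_2$.

Suppose that this fails along a sequence $R\to\infty$. By Theorem \ref{allard}, $\Gamma/R$ is a normal graph over $\C$ which tends to $\C$ in $C^1$, and $|\nabla u|/\sqrt{2G(\lambda)}\to1$ uniformly on $\Gamma\cap\mathcal A_R$. In particular, $\nu$ tends uniformly to the normal of $\C$, and $|\nu_j|\geq c>0$ on the support of $\chi_j$. We rescale and transport $\eta$ to $\C$ by the graph map, which preserves parities, and we normalize $\int_\C\eta^2=1$.

Since \eqref{level} fails, the functions $\phi_j=\chi_j\eta/\nu_j$ are bounded in $H^1$. Along a subsequence they converge weakly in $H^1$ and strongly in $L^2$. Hence $\eta=\sum_j\chi_j\nu_j\phi_j$ converges in $L^2$ to some $\bar\eta\in H^1$. This limit is nonzero, has compact support in $\C\setminus\{0\}$, and is odd in $x_1$ and $x_2$. Denoting now by $\nu$ the normal of $\C$, lower semicontinuity gives
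$$\sum_{j=1}^p\int_\C\nu_j^2\,\Big|\nabla\frac{\chi_j\bar\eta}{\nu_j}\Big|^2\leq\int_\C\Big(P+\frac{\Lambda''}{|x|^2}\Big)\bar\eta^2.$$
Each $\nu_j$ is a Jacobi field on $\C$, and each $\nabla\chi_j$ is tangent to $\C$. Thus the left-hand side equals
$$\sum_jQ_\C(\chi_j\bar\eta)=Q_\C(\bar\eta)+\int_\C P\bar\eta^2.$$
This contradicts \eqref{hardycone}, and the claim is proved.

\smallskip
\emph{Step 2.} Let $\xi\in X$ be supported in $\mathcal A_R$. For $R$ large we have $G''(u)>0$ on the support of $\chi_0\xi$, and thus $Q_u(\chi_0\xi)\geq0$. By \eqref{IMS} and \eqref{ground},
$$Q_u(\xi)\geq\sum_{j=1}^p\int_Tu_j^2\,\Big|\nabla\frac{\chi_j\xi}{u_j}\Big|^2-\int P\xi^2 .$$
We use the coarea formula in $T$, and apply \eqref{level} to $\eta=\xi/|\nabla u|$. This gives
\begin{equation}\label{step2}
Q_u(\xi)\geq\Lambda''\int\frac{\xi^2}{|x|^2}-\frac{C}{R^2}\int_{\R^n\setminus T}\xi^2,
\end{equation}
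with $C$ independent of $b$ and $R$.

\smallskip
\emph{Step 3.} Take smooth functions $\beta_1,\beta_2$ of $u$ with $\beta_1^2+\beta_2^2=1$, such that $\beta_2=1$ where $1-|u|\leq b$ and $\beta_2=0$ where $1-|u|\geq\sqrt b$. By \eqref{modica}, $|\nabla u|\leq C(1-|u|)$. Hence a logarithmic interpolation gives $|\nabla\beta_i|\leq C/|\log b|$. We have $Q_u(\beta_1\xi)\geq0$, since $\beta_1\xi\in X$. Also, $G''(u)\geq c>0$ on the support of $\beta_2$. By \eqref{IMS},
$$c\int_{\R^n\setminus T}\xi^2\leq Q_u(\xi)+\frac{C}{|\log b|^2}\int\xi^2 .$$
Inserting this in \eqref{step2}, we arrive at
$$\Big(1+\frac{C}{R^2}\Big)Q_u(\xi)\geq\Big(\Lambda''-\frac{CL^2}{|\log b|^2}\Big)\int\frac{\xi^2}{|x|^2}.$$
We conclude by choosing $b$ small and then $R$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}(b)]
We show that $J=x_1u_2-x_2u_1$ vanishes. The same argument applies to any two indices of the same group, and this proves the result.

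The function $J$ is odd in $x_1$ and $x_2$, and solves the linearized equation. Hence
\begin{equation}\label{cacc}
Q_u(J\zeta)=\int J^2|\nabla\zeta|^2
\end{equation}
for every Lipschitz $\zeta$ with compact support. By \eqref{Lambda}, we can choose $\gamma$ and $\Lambda'$ with $(n-1)/2<\gamma<\sqrt{\Lambda'}<\sqrt\Lambda$. Since $|J|\leq|x||\nabla u|$, Lemma \ref{energy} gives
\begin{equation}\label{finite}
\int_{\{|x|>1\}}J^2|x|^{-2\gamma-2}<\infty .
\end{equation}
From Lemma \ref{hardy}, \eqref{IMS}, and the fact that $Q_u\geq0$ on $X$, we have
$$Q_u(\xi)\geq\Lambda'\int_{\{|x|>2R_0\}}\frac{\xi^2}{|x|^2}-C\int_{B_{2R_0}}\xi^2\qquad\text{for all }\xi\in X.$$
We apply this to $\xi=J\zeta_R$, where $\zeta_R=\min\{1,(R/|x|)^\gamma\}$ and $R>2R_0$. A cut-off at infinity is removed thanks to \eqref{finite}. Since $|\nabla\zeta_R|\leq\gamma\zeta_R/|x|$, \eqref{cacc} leads to
$$(\Lambda'-\gamma^2)\int_{\{|x|>2R_0\}}\frac{J^2\zeta_R^2}{|x|^2}\leq C\int_{B_{2R_0}}J^2 .$$
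Letting $R\to\infty$, we deduce that $\int J^2|x|^{-2}<\infty$.

We finish with the Liouville argument of \cite{BCN}. Let $\zeta$ be a standard cut-off function, equal to $1$ in $B_R$ and supported in $B_{2R}$. By \eqref{ground} and \eqref{cacc},
$$\int_{B_R}u_1^2\,|\nabla(J/u_1)|^2\leq C\int_{B_{2R}\setminus B_R}\frac{J^2}{|x|^2}\longrightarrow0\quad\text{as }R\to\infty.$$
Thus $J/u_1$ is constant. Being odd in $x_2$, it is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We only need to check \eqref{lim}. The limit of $u$ as $x_i\to\infty$ is a stable solution in $\R^{n-1}$, and it is even in each coordinate. By Theorem \ref{stableDG} it equals $1$ or $-1$. It lies above $u$ if $i\leq p$ and below $u$ if $i>p$, and this determines the sign.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro}]
A solution with finite Morse index is stable outside of a compact set. Then $\C_{p,q}$ is stable, by Theorems \ref{main} and \ref{blow}(b). This requires $n-2\leq(n-3)^2/4$, which is false for $4\le n\leq7$. In the second statement, Theorem \ref{main} gives $u=u(s,t)=-u(t,s)$. Since $u$ increases with $s$, it is positive in $\{s>t\}$. Thus $u$ is the saddle-shaped solution.
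\end{proof}

\section{A counter-example in dimension $n=9$}

In this section $f(u)=u-u^3$. We begin with an elementary fact.

\begin{lemma}\label{onetype}
Let $u$ be a bounded solution of \eqref{AC} which is even in each coordinate. If $u$ is nondecreasing in every $|x_i|$, or nonincreasing in every $|x_i|$, then it is constant.
\end{lemma}

\begin{proof}
We treat the first case, by induction on $n$. We may assume that $u$ depends on all the variables, and hence that it is strictly monotone in each of them. Its limit as $x_i\to\infty$ is stable, and is constant by induction. Thus this limit is $1$. It follows that $u\to1$ at infinity, and then $1-u$ and $\nabla u$ decay exponentially. The quantity
$$\int_{\{x_1=c\}}\Big\{\frac12|\nabla u|^2+G(u)-u_1^2\Big\}$$
does not depend on $c$ (this is the Hamiltonian identity of \cite{Gu}), and hence it is zero. At $c=0$ we have $u_1=0$. Thus $G(u(0))=0$, a contradiction.
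\end{proof}

We write points of $\R^9$ as $(x^1,y,x^2)\in\R^4\times\R\times\R^4$, and we set
$$s=|x^1|,\qquad t=|x^2|,\qquad\rho=\sqrt{s^2+y^2}.$$
Let $h(u)=4u+f(u)$, so that $2\leq h'=5-3u^2\leq5$ in $[-1,1]$. The operator $\mathcal G=(4-\Delta)^{-1}$ is the convolution with a positive, radially decreasing kernel of mass $1/4$. It maps functions bounded by $4$ into functions bounded by $1$ with a fixed Lipschitz constant $L_0$.

Let $K$ be the set of $L_0$-Lipschitz functions $v=v(s,|y|,t)$ with values in $[-1,1]$ which are nondecreasing in $s$ and $|y|$, and nonincreasing in $t$. This set is convex, and compact for local uniform convergence. Note that $\mathcal G$ preserves these symmetry and monotonicity properties.

Let $w$ and $w_\lambda$ be as in Theorem \ref{saddle}, and fix $\eta$ with $0<w_{\lambda_0}(0)<\eta<1$. Let $\mathcal S$ be the set of solutions $u\in K$ of \eqref{AC}, with $u(0)=0$ and $u\not\equiv0$, which either depend only on $(\rho,t)$ or do not depend on $s$.

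\begin{lemma}\label{point}
There is a point $\bar x=(0,Y,0)$ such that $u(\bar x)>\eta$ for all $u\in\mathcal S$.
\end{lemma}

\begin{proof}
Each $u\in\mathcal S$ is strictly monotone in some variable, and hence is stable in a coordinate half-space. The zero solution is not stable in any half-space. Therefore $\mathcal S$ is compact. For $u\in\mathcal S$, the limit of $u$ as $y\to\infty$ depends only on $t$. By Lemma \ref{onetype} it is a constant, equal to $0$ or $1$. If it were $0$, we would have $u\leq0=u(0)$ and thus $u\equiv0$. Hence $u(0,Y,0)$ increases to $1$ as $Y\to\infty$. By Dini's theorem, the convergence is uniform on $\mathcal S$.
\end{proof}

We will construct a solution $u\in K$ with $u(0)=0$ and $u(\bar x)=\eta$. To do so, we modify the equation far from the origin. Given $R>0$, let $\chi$ be a smooth nonincreasing function with $\chi=1$ in $[0,R]$ and $\chi=0$ in $[R+1,\infty)$. For $a\in[-1,0]$ and $\tau\in[0,1]$, define
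$$\omega=(1-\tau)\,w(s,t)+\tau\,w(\rho,t),\qquad g=\frac{\omega+a}{1+a\omega},$$
$$\psi^-=g-2\chi(\rho),\qquad\psi^+=g+2\chi(t),\qquad \Pi v=\min\{\psi^+,\max\{\psi^-,v\}\}.$$
Since $|\omega|<1$, these functions depend continuously on $(a,\tau)$, locally uniformly in $\R^9$. If $v\in K$, then $\Pi v$ takes values in $[-1,1]$ and has the symmetry and monotonicity of the functions in $K$. Consider the problem
\begin{equation}\label{approx}
v=\mathcal G\big(h(\Pi v)\big),\qquad v\in K.
\end{equation}
In $B_R$ we have $\Pi v=v$, and thus $v$ solves the Allen--Cahn equation there.

\begin{lemma}\label{sides}
Let $v$ be a solution of \eqref{approx}.
\begin{enumerate}
\item[(a)] If $a=-1$, then $v\equiv-1$.
\item[(b)] If $a=0$, then $v\geq w(s,t)$.
\item[(c)] If $\tau=0$, then $v(x^1,y,x^2)\leq w_{\lambda_0}(x^1,x^2)$.
\item[(d)] If $\tau=1$ and $a>-1$, then $v$ depends only on $(\rho,t)$, and $v_1>0$ in $\{x_1>0\}$.
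\end{enumerate}
\end{lemma}

\begin{proof}
(a) Here $g\equiv-1$. Hence $\Pi v\leq v$, and $\Pi v=-1$ for $t\geq R+1$. The limit $\bar v(t)\geq v$ of $v$ as $s,y\to\infty$ is therefore a subsolution of \eqref{AC} in $\R^4$. It satisfies $\bar v<1$ and, by the decay of the kernel of $\mathcal G$, $\bar v+1\leq Ce^{-3t/2}$. Since $3/2>\sqrt2$, we have $\bar v<u_0(x_9+c)$ for $t$ large, locally uniformly in $c$. For $c$ large this inequality holds everywhere. As $c$ decreases, the strong maximum principle excludes a first contact point. Letting $c\to-\infty$, we get $\bar v\equiv-1$.

\smallskip
(b) We regard $w=w(s,t)$ as a function in $\R^9$. Let $D=\{s<R+1,\ |y|<R+1\}$. Since $g=\omega\geq w$, we have $\Pi v\geq\min\{v,w\}$ everywhere, and $\Pi v\geq w$ outside of $D$. Thus the order preserving map
$$z\longmapsto\mathcal G\big(1_D\,h(z)+1_{\R^9\setminus D}\,h(w)\big)$$
sends $\min\{v,w\}$ to a smaller or equal function. The iterates decrease to a fixed point $z$ with $-1\leq z\leq\min\{v,w\}$. It suffices to show that
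$$d:=w-z=\mathcal G\big(1_D(h(w)-h(z))\big)$$
vanishes. Note that $d$ is even in $y$, and that either $d\equiv0$ or $d>0$ everywhere. By Theorem \ref{saddle}(a) and a standard barrier, $1+w$ decays exponentially in $D$ as $t\to\infty$. Hence $d$ and $\nabla d$ decay exponentially, and $d\in H^2(\R^9)\cap C^1(\R^9)$.

Let $\Phi=G(w-d)-G(w)+G'(w)d$. Since $G''\leq2$ in $[-1,1]$, we have $\Phi\leq d^2$. Set $\Psi=\Phi$ in $D$ and $\Psi=2d^2$ outside of $D$. Then $\Delta d=\partial\Psi/\partial d$. Denoting by $\nabla'$ the gradient in $(x^1,x^2)$, it follows that
$$H(y)=\int_{\R^8}\Big\{\frac12|\nabla'd|^2-\frac12d_y^2+\Psi\Big\}$$
is constant in $[0,R+1)$ and in $(R+1,\infty)$. It vanishes in the second interval, by the decay of $d$. Computing its jump at $y=R+1$, we find
$$H(0)=-\int_{\{s<R+1,\ y=R+1\}}(2d^2-\Phi)\leq-\int_{\{s<R+1,\ y=R+1\}}d^2 .$$
On the other hand, $d_y=0$ at $y=0$, and therefore
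$$H(0)\geq\int_{\{y=0\}}\Big\{\frac12|\nabla'd|^2+\Phi\Big\}\geq0 .$$
Indeed, the last integral is the difference between the energies of $w-d|_{y=0}$ and of $w$ in $\R^8$, and $w$ is a global minimizer. Thus $d$ vanishes somewhere, and hence $d\equiv0$.

\smallskip
(c) Here $g\leq w$, and $g$ does not depend on $y$. The limit $\bar v\geq v$ of $v$ as $y\to\infty$ satisfies $\bar v=\mathcal G(h(\hat v))$ in $\R^8$, where $\hat v=\min\{\psi^+,\max\{g,\bar v\}\}$. We have $\hat v\leq\max\{w,\bar v\}$ everywhere, and $\hat v\leq w$ for $t\geq R+1$. In particular, $\bar v<1$.

Choose $S$ such that $w\geq\sqrt{2/3}$ in $\{s\geq S,\ t\leq R+1\}$, and note that $h'\leq3$ in $[\sqrt{2/3},1]$. Let $N=\{s\leq S,\ t\leq R+1\}$. Suppose that $z=\bar v-w_\lambda$ is nonpositive in $N$. Since $w<w_\lambda$, we then have
$$(4-\Delta)z=h(\hat v)-h(w_\lambda)\leq3z^+\quad\text{in }\R^8,$$
and the left-hand side is negative for $t\geq R+1$. Hence $z\leq\frac34\sup z^+$. This gives $z\leq0$, and then $z<0$, in all of $\R^8$.

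As $N$ is compact, the set of $\lambda\geq\lambda_0$ for which $\bar v\leq w_\lambda$ in $N$ is therefore open and closed in $[\lambda_0,\infty)$. It contains all large $\lambda$, and hence it contains $\lambda_0$. By the above, $\bar v\leq w_{\lambda_0}$ in $\R^8$.

\smallskip
(d) Now $\psi^\pm$ depend only on $(\rho,t)$. Let $c=h'(v)$ in $\{\psi^-<v<\psi^+\}$ and $c=0$ elsewhere, and let $\mathcal L=-\Delta+4-c$. Outside of that set, $\nabla\Pi v$ agrees almost everywhere with $\nabla\psi^-$ or $\nabla\psi^+$. Differentiating \eqref{approx}, we find that $J=x_1v_y-yv_1$ and $v_1$ belong to $W^{2,r}_{\rm loc}$ for all $r<\infty$, and that
$$\mathcal LJ=0,\qquad\mathcal Lv_1\geq0\qquad\text{in }\{x_1>0\}.$$
The inequality is strict where $\rho,t>R+1$, since $\Pi v=g$ there. Hence $v_1>0$ in $\{x_1>0\}$, and $v_1$ has nonzero normal derivative on $\{x_1=0\}$.

The set $\{\psi^-<v<\psi^+\}$ is contained in $\{t<R+1\}\cup\{\rho<R+1\}$. Since $a>-1$, on this set we have $v>g\to1$ as $\rho\to\infty$, and $v<g\to-1$ as $t\to\infty$. Thus $c\leq3$ outside of some closed ball $B$.

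Both $J$ and $v_1$ vanish on $\{x_1=0\}$. Let $\mu\geq0$ be the least constant such that $|J|\leq\mu v_1$ in $B\cap\{x_1>0\}$. Since $4-c\geq1$ outside of $B$ and $J$ grows at most linearly, the maximum principle extends this inequality to all of $\{x_1>0\}$. If $\mu>0$, the functions $\mu v_1\pm J$ are nonnegative supersolutions and are not solutions. They are then positive, with nonzero normal derivative on $\{x_1=0\}$, and this contradicts the minimality of $\mu$. Hence $J\equiv0$, and $v$ depends only on $(\rho,t)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{counter}]
Let $\pi_1$ and $\pi_2$ be the nearest point projections of $\R$ onto $[-1,0]$ and $[0,1]$. The map
$$(v,a,\tau)\longmapsto\Big(\mathcal G\big(h(\Pi v)\big),\ \pi_1\big(a-v(0)\big),\ \pi_2\big(\tau+\eta-v(\bar x)\big)\Big)$$
is continuous from $K\times[-1,0]\times[0,1]$ into itself. By the Schauder--Tychonoff theorem it has a fixed point $(v^R,a,\tau)$, and $v^R$ solves \eqref{approx}.

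If $v^R(0)>0$, then $a=-1$. If $v^R(0)<0$, then $a=0$. These cases are excluded by parts (a) and (b) of Lemma \ref{sides}. Hence $v^R(0)=0$, and also $a>-1$.

If $v^R(\bar x)>\eta$, then $\tau=0$. This is excluded by part (c), since $w_{\lambda_0}(0)<\eta$. If $v^R(\bar x)<\eta$, then $\tau=1$. By part (d), $v^R$ then depends only on $(\rho,t)$ and is stable in $B_R\cap\{x_1>0\}$. If this happened along a sequence $R\to\infty$, a limit of the $v^R$ would be stable in a half-space, and hence nonzero. It would belong to $\mathcal S$ and be at most $\eta$ at $\bar x$, contradicting Lemma \ref{point}.

Thus $v^R(\bar x)=\eta$ for all large $R$. A subsequence converges to a solution $u\in K$ of \eqref{AC} in $\R^9$ with
$$u(0)=0\qquad\text{and}\qquad u(\bar x)=\eta>0 .$$
In particular, $u$ depends on $y$. By Lemma \ref{point}, $u\notin\mathcal S$. Hence $u$ depends on $s$, and it is not a function of $(\rho,t)$ alone. By Lemma \ref{onetype}, it also depends on $t$. The strong maximum principle now shows that $u$ is $(5,4)$-monotone, and we have seen that it is not invariant under $O(5)\times O(4)$.

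Finally, the limits of $u$ as $s\to\infty$ and as $t\to\infty$ are even stable solutions in $\R^5$. Thus \eqref{lim} holds, by Theorem \ref{stableDG}. The cone given by Theorem \ref{general}(a) is invariant under $O(4)\times O(4)$, and it is not $\C_{5,4}$ by Theorem \ref{general}(b). It is therefore the cylinder $\{s=t\}$.
\end{proof}

\end{document}
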